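# The optimal decay exponent for damped waves on the two-torus is 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every nonzero bounded damping on the square two-torus, waves decay at rate $t^{-1/2}$. Anantharaman and Léautaud asked whether this rate is optimal. The slowest known examples decay like $t^{-2/3}$. We show that the exponent $1/2$ is optimal. There are Hölder continuous dampings with decay exponent arbitrarily close to $1/2$, and there is a measurable set whose indicator has exponent exactly $1/2$. We also show that every damping bounded below on an open set has exponent strictly greater than $1/2$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. A *damping* is a function $0\le b\in L^\infty(\mathbb T^2)$ that is not almost everywhere zero. Consider
$$\partial_t^2u-\Delta u+b\,\partial_tu=0,\qquad \mathcal E(t)=\tfrac12\big(\|\nabla u\|^2+\|\partial_tu\|^2\big).$$
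Unmarked norms are $L^2$ norms. The *decay exponent* $\alpha(b)$ is the supremum of the $\alpha>0$ for which all solutions satisfy
$$\mathcal E(t)^{1/2}\le Ct^{-\alpha}\big(\|u(0)\|_{H^2}+\|\partial_tu(0)\|_{H^1}\big).\tag{1}$$

The operator $P_b(q)=-\Delta-q^2+iqb$ is invertible for $q>0$. By [AL, Proposition 2.4], which rests on [BT],
$$\text{(1) holds}\iff \|P_b(q)^{-1}\|=O(q^{1/\alpha-1})\quad\text{as } q\to+\infty.\tag{2}$$

### Previous results

- Anantharaman and Léautaud [AL] showed that Schrödinger observability implies (1) with $\alpha=1/2$. Observability holds from open sets by Jaffard [Ja], and from sets of positive measure by Burq and Zworski [BZ]. Hence $\alpha(b)\ge1/2$ for every damping. The third open question in [AL] asks whether this rate is optimal. Kleinhenz [K2] posed an endpoint version.
- The indicator of a strip has exponent $2/3$, by Nonnenmacher [AL, Appendix] and Stahn [Sta]. Dampings vanishing like $x_+^\theta$ at the edge of a strip have exponent $(\theta+2)/(\theta+3)$ [K1, DK].
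- Kleinhenz and Wang [KW] obtained exponents in $(1/2,2/3)$ using *unbounded* coefficients. They point out that no bounded example was known in that range.
- Deng [De] recently proved $\|P_b(q)^{-1}\|=o(q)$ for every damping, so the decay is always $o(t^{-1/2})$. This answers [K2] negatively but gives no gain in the exponent.

To my knowledge, the best previous bounds were therefore $1/2\le\inf_b\alpha(b)\le2/3$.

### New results

**Theorem 1.**

(a) For every $\theta\in(0,1)$ and $\varepsilon>0$ there is a damping $b\in C^{0,\theta}(\mathbb T^2)$ with $\alpha(b)\le\frac1{2-\theta}+\varepsilon$.

(b) For every $\varepsilon>0$ there is a nonempty open set $\Omega$ with $\alpha(\mathbf 1_\Omega)\le\frac12+\varepsilon$.

(c) There is a set $\Omega$ of positive measure with $\alpha(\mathbf 1_\Omega)=\frac12$.

**Theorem 2.** If a damping satisfies $b\ge c>0$ a.e. on a disc $\omega$, then $\alpha(b)\ge\frac12+\varepsilon_\omega$, where $\varepsilon_\omega>0$ depends only on $\omega$.

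Thus $\inf\alpha(b)=1/2$, both over bounded dampings and over continuous ones. The infimum is attained in the first class and not in the second. The upper bounds in Theorem 1 extend to $\mathbb T^d$, $d\ge3$, by taking $b$ independent of the other variables.

### Method

Our construction resembles the idea of Stolk [Sto]: replace the wave equation by one-way equations, and add a damping that leaves the wanted waves untouched while absorbing the others. No theorem of [Sto] is needed.

Our wanted wave is a sum of beams $a_\kappa(x)e^{2\pi im\kappa\cdot x}$, where $\kappa$ runs over the lattice points of a circle $|\kappa|=\lambda$ and $m$ is large. Each envelope solves a one-way equation
$$-4\pi im\,\kappa\cdot\nabla a_\kappa-\Delta a_\kappa-\lambda^2Ea_\kappa=\lambda^2g,$$
whose source $g$ is supplied by the damping. Up to $O(1/m)$, the envelope is a profile $\varphi$ depending on the transverse variable, and $-\varphi''-E\varphi$ is the average of $g$ over closed geodesics.

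Stolk's damping selects waves because it is pseudodifferential. Ours must be a function, so we use interference: we place it where the beams cancel to high order. Sections 2–5 construct profiles that cancel on the support of their own source. Section 6 proves Theorem 1. Section 7, which is independent of the rest, proves Theorem 2.

## 2. Directions and relations

Fix an integer $N\ge4$. Constants in Sections 2–6 may depend on $N$. Put $d=N+2$.

Choose eight disjoint *blocks*, each consisting of $2d+1$ primes congruent to $1$ mod $4$. Let $\lambda^2$ be the product of all these primes. Identify $\mathbb Z^2$ with $\mathbb Z[i]$, write $e^\perp=ie$, and factor each prime as $p=\pi_p\bar\pi_p$. Let $e_1,\dots,e_J$ be the numbers
$$\epsilon\prod_p\varpi_p,\qquad \epsilon\in\{1,i\},\quad\varpi_p\in\{\pi_p,\bar\pi_p\}.$$
They are primitive and pairwise non-parallel. Both $\{\pm e_j\}$ and $\{\pm e_j^\perp\}$ are the set of all lattice points of length $\lambda$.

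A *relation* is a vector $(c_i)_{i\le J}$ such that $\sum_ic_iP(e_i)=0$ for every polynomial $P$ on $\mathbb R^2$ of degree at most $d$.

**Lemma 3.** For each $j$ there are disjoint sets $S^1,\dots,S^4\subset\{1,\dots,J\}\setminus\{j\}$ with the following property. If $Q$ is large enough, then for each $a\le4$ and each integer $|y|\le Q$ there is an integer relation supported in $\{j\}\cup S^a$ with $c_j=y$ and all $|c_i|\le Q$.

*Proof.* We use a product of Prouhet type. Index the primes of one block as $p_l$, $|l|\le d$. Let $\varpi_l$ be the corresponding factor of $e_j$, and put $\zeta_l=\bar\varpi_l/\varpi_l$. For $T\subset\{-d,\dots,d\}$, the points $e_T=e_j\prod_{l\in T}\zeta_l$ are distinct members of our list. For $|k|\le d$,
$$\sum_T\Big(\prod_{l\in T}(-\zeta_l^{-l})\Big)e_T^k=e_j^k\prod_l(1-\zeta_l^{k-l})=0.$$
On the circle $|z|=\lambda$, a polynomial of degree at most $d$ is a combination of the $z^k$ with $|k|\le d$. So the real parts of these coefficients form a relation $c'$. It has $c'_j=1$ and $|c_i'|\le1$, and $D'c'$ is integral for $D'=\prod_lp_l^d$.

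Relations from different blocks have supports meeting only in $j$. Group the blocks into four pairs, and let $c',c''$ and $D',D''$ belong to one pair. Since $D'$ and $D''$ are coprime, we can write $y=y'+y''$ with $D'\mid y'$, $D''\mid y''$ and $|y'-y/2|\le D'D''$. Then $y'c'+y''c''$ works whenever $Q\ge2D'D''$. ∎

Define the Radon transforms $R_j:L^2(\mathbb T^2)\to L^2(\mathbb T)$ by
$$\int_{\mathbb T}(R_jg)\psi=\int_{\mathbb T^2}g(x)\psi(e_j\cdot x)\,dx .$$
Equivalently, $\widehat{R_jg}(k)=\hat g(ke_j)$. Hence
$$R_j[f(e_j\cdot x)]=f,\qquad R_i[f(e_j\cdot x)]=\textstyle\int f\ \ (i\ne j),\qquad R_j[g(2\,\cdot)]=(R_jg)(2\,\cdot).\tag{3}$$

A *profile* is a real $C^{1,1}$ function on $\mathbb T$. For a $J$-tuple $v$ of profiles, define the *defect*
$$D_v=\sum_{|\gamma|\le N}\big(|h_\gamma|+|\nabla h_\gamma|^2\big),\qquad h_\gamma(x)=\sum_ie_i^\gamma\,v_i(e_i\cdot x).$$
Here $e^\gamma$ is a monomial in the two coordinates of $e$.

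We first allow many profiles in each direction. Let $(v_\ell)_{\ell\in\mathcal L}$ be a finite family of profiles, indexed by *labels*. For $\boldsymbol\ell\in\mathcal L^J$, let $D_{\boldsymbol\ell}$ be the defect of $(v_{\ell_1},\dots,v_{\ell_J})$. A *source* is a family $g=(g_{\boldsymbol\ell})_{\boldsymbol\ell\in\mathcal L^J}$ of real functions in $L^2(\mathbb T^2)$. Its *force* is the family
$$f_{j,\ell}=\sum_{\boldsymbol\ell:\ \ell_j=\ell}R_jg_{\boldsymbol\ell}.$$
Families carry the Hilbert direct sum norm.

## 3. A two-scale lemma

We use quadratic B-splines. Put
$$\beta_-(\sigma)=(1-\sigma)^2,\qquad\beta_0(\sigma)=6-2\sigma^2,\qquad\beta_+(\sigma)=(1+\sigma)^2.$$
Let $B_Q$ be the set of combinations of these with integer coefficients in $[-Q,Q]$. Their integer span contains $8$, $4\sigma$ and $8\sigma^2$. Fix an integer $Q$ so large that Lemma 3 holds and $B_Q$ contains $8\sigma^a$ and $8(\sigma+1)^a$ for $a=0,1,2$.

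Take $\epsilon\in\{0,1\}$ and a $6$-periodic integer sequence $(y_k)$ in $[-Q,Q]$ that has three consecutive zeros. Set
$$W(2k+\epsilon+\sigma)=y_{k-1}\beta_-(\sigma)+y_k\beta_0(\sigma)+y_{k+1}\beta_+(\sigma),\qquad|\sigma|\le1.$$
Then $W$ is $C^{1,1}$, is $12$-periodic, and vanishes on an interval. Let $\mathcal F$ be the finite family of profiles $w(s)=W(12s)$, indexed by these choices. It contains $0$ and is symmetric under $w\mapsto-w$.

**Lemma 4.** Let $(v_\ell)$ consist of the profiles $w(s)$ and $\frac14w(2s)$, $w\in\mathcal F$. Suppose that real functions $f_{j,\ell}\in L^2(\mathbb T)$ satisfy
$$\sum_\ell\int f_{j,\ell}\,(1,\ v_\ell,\ v_\ell',\ v_\ell'')=(0,0,0,0)\qquad\text{for each }j.\tag{4}$$
Then $f$ is the force of a source $g$ with $\|g\|\le C\|f\|$, each $g_{\boldsymbol\ell}$ being supported in $Z_{\boldsymbol\ell}=\{D_{\boldsymbol\ell}=0\}$.

*Proof.* Dilate the circle and the torus by $24$, and multiply the profiles by $4$. They become the *coarse* profiles $4W(S/2)$ and the *fine* profiles $W(S)$ on $\mathbb R/24\mathbb Z$.

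Each profile $v$ is polynomial on *cells* $(t-1,t+1)$, where $t$ runs through one parity class of $\mathbb Z/24$. Call $\sigma\mapsto v(t+\sigma)$ its *piece* at $t$. For each $t$, every element of $B_Q$ is the piece at $t$ of some fine profile.

Coarse pieces lie in $B_{4Q}$. Indeed, a piece of $W$ with coordinates $(y_-,y_0,y_+)$ gives two pieces of $4W(S/2)$, with coordinates
$$(3y_-+y_0,\ y_-+3y_0,\ 3y_0+y_+)\quad\text{and}\quad(y_-+3y_0,\ 3y_0+y_+,\ y_0+3y_+).$$

**Step 1: gates.** A *gate* consists of $k\in(\mathbb Z/24)^2$ and labels $\ell_i$ having pieces $y_i$ at $t_i=e_i\cdot k$, such that $(y_i)$ is a polynomial-valued relation. Let
$$U=\{z\in\mathbb R^2:|e_i\cdot z|<1\text{ for all }i\}.$$
For $|\gamma|\le N$ and $a\le2$, the polynomial $e\mapsto e^\gamma(e\cdot z)^a$ has degree at most $d$. Hence $k+U\subset Z_{\boldsymbol\ell}$ for every gate.

Fix $j$. For $y\in B_Q$, apply Lemma 3 to the three coordinates of $y$. This gives a $B_Q$-valued relation $c^a(y)$ supported in $\{j\}\cup S^a$, with $j$-th entry $y$.

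Every $y\in B_{4Q}$ is a sum $y^1+\dots+y^4$ with $y^a\in B_Q$. The relation $\sum_ac^a(y^a)$ has $j$-th entry $y$, and its other entries lie in $B_Q$. Since $e_j$ is primitive, $e_j\cdot k$ takes every value. So every cell of every label occurs in position $j$ of some gate.

**Step 2: closed range.** Let $\mathcal R$ map $g\in\bigoplus L^2(Z_{\boldsymbol\ell})$ to its force. Then
$$(\mathcal R^*\psi)_{\boldsymbol\ell}=\mathbf 1_{Z_{\boldsymbol\ell}}\sum_i\psi_{i,\ell_i}(e_i\cdot x).$$
In $(\mathcal R\mathcal R^*\psi)_{j,\ell}$, the terms with $i\neq j$ are integral operators with bounded kernels, because $x\mapsto(e_i\cdot x,e_j\cdot x)$ preserves Haar measure. They are therefore compact.

The terms with $i=j$ multiply $\psi_{j,\ell}$ by $\sum_{\ell_j=\ell}R_j\mathbf 1_{Z_{\boldsymbol\ell}}$. Since $|e_i\cdot e_j|<\lambda^2$ for $i\ne j$, the set $U$ contains a rectangle
$$\{\sigma e_j/\lambda^2+re_j^\perp:\ |\sigma|<1,\ |r|<c\}.$$
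By Step 1, the multiplier is bounded below by a positive constant.

Thus $\mathcal R\mathcal R^*$ is self-adjoint and Fredholm, so it is boundedly invertible on $(\ker\mathcal R^*)^\perp$. By (4), it remains to prove that every $\psi\in\ker\mathcal R^*$ has the form
$$\psi_{j,\ell}=a_{j,0}+a_{j,1}v_\ell+a_{j,2}v_\ell'+a_{j,3}v_\ell''\tag{5}$$
with constants $a_{j,r}$.

**Step 3: $\psi$ depends only on the piece.** Every gate gives
$$\sum_i\psi_{i,\ell_i}(t_i+e_i\cdot z)=0\qquad\text{for a.e. }z\in U.\tag{6}$$
Fix $j$. Applying $\prod_{i\ne j}(e_i^\perp\cdot\nabla)$ to (6) shows that $\psi_{j,\ell}$ is a polynomial of degree less than $J$ on each cell of $\ell$.

Suppose $v_{\ell'}=v_\ell$ on a subinterval $I$ of a cell of $\ell$. Take a gate containing that cell and replace $\ell_j=\ell$ by $\ell'$. The defect still vanishes where $t_j+e_j\cdot z\in I$, so (6) still holds there. Subtracting gives
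$$\psi_{j,\ell'}=\psi_{j,\ell}\quad\text{on }I.\tag{7}$$
In particular, on a cell, $\psi_{j,\ell}(t+\cdot)$ is a polynomial $\Psi_t(y)$ depending only on $t$ and on the piece $y$.

**Step 4: $\Psi_t$ is affine.** Let $y^1,\dots,y^4\in B_Q$, and suppose their sum is a piece at $t$. Fix $k$ with $e_j\cdot k=t$. Take (6) for the relation $\sum_ac^a(y^a)$, subtract (6) for each $c^a(y^a)$, and add three times (6) for the zero relation. The sets $S^a$ are disjoint, so all terms with $i\ne j$ cancel. We get
$$\Psi_t\Big(\sum_ay^a\Big)-\Psi_t(0)=\sum_a\big(\Psi_t(y^a)-\Psi_t(0)\big).$$
Adding or subtracting basis elements one at a time gives $\Psi_t(y)=\Psi_t(0)+A_ty$ on $B_Q$, where $A_t$ is linear on quadratic polynomials. The same identity then extends this formula to all pieces at $t$.

**Step 5: translation.** Let $\tau y(\sigma)=y(\sigma+1)$. A profile with piece $y$ at $t$ and a profile with piece $\tau y$ at $t+1$ agree on $(t,t+1)$. Apply (7) with $y=0,8,8\sigma,8\sigma^2$. This gives
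$$\tau\Psi_t(0)=\Psi_{t+1}(0),\qquad\tau A_t=A_{t+1}\tau .$$
Go once around the circle. The polynomial $\Psi_t(0)$ is periodic, so it is a constant independent of $t$. Also $\tau^{24}A_t=A_t\tau^{24}$.

On polynomials of bounded degree, $\partial=\frac1{24}\log\tau^{24}$ is a polynomial in $\tau^{24}$. So $A_t$ commutes with $\partial$. Then $A_t(\sigma^2)$ has degree at most two and determines $A_t$, so $A_t=a_1+a_2\partial+a_3\partial^2$. This operator commutes with $\tau$, so it is independent of $t$. This proves (5). ∎

## 4. A cascade of scales

We want the force on each profile $v$ to be $-v''-Ev$. The choice of $E$ takes care of the second moment in (4), but not the fourth. We pass the fourth moment to finer and finer scales, until the profiles are so small that no cancellation is needed.

For $n\ge2$, consider the family
$$v_{k,w}(s)=4^{-k}w(2^ks),\qquad0\le k\le n,\quad w\in\mathcal F.\tag{8}$$

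**Lemma 5.** There is $E_n\in(0,C]$ such that, for each $j$, the family (8) has a source $g^j$ with the following properties.

- Its force is $-v_\ell''-E_nv_\ell$ in direction $j$, and zero in all other directions.
- $\|g^j\|\le Cn^2$.
- $D_{\boldsymbol\ell}\le C4^{-n}$ on $\operatorname{supp}g^j_{\boldsymbol\ell}$.

*Proof.* Let $I_r=\sum_w\|w^{(r)}\|^2$ for $r=0,1,2$. Then $I_1^2<I_0I_2$ by Cauchy–Schwarz, since $w''$ is piecewise constant and is not proportional to $w\ne0$. For a family $f=(f_w)$ put
$$\mu(f)=\sum_w\int f_w\,(1,w,w',w'').$$
Define $E=E_n$ by $\sum_{k=0}^n4^{-k}(I_1-4^{-k}EI_0)=0$. Then $0<E\le C$.

The required force at level $k$ is $f^k_w(2^ks)$, where $f^k_w=-w''-4^{-k}Ew$. By the symmetry of $\mathcal F$,
$$\mu(f^k)=(0,a_k,0,c_k),\qquad a_k=I_1-4^{-k}EI_0,\quad c_k=-I_2+4^{-k}EI_1.$$
Put
$$a_k^*=4^k\sum_{i<k}4^{-i}a_i=-4^k\sum_{i=k}^n4^{-i}a_i=O(1),\qquad c_k^*=\sum_{i<k}c_i=O(n).$$
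Since $I_1^2<I_0I_2$, there are unique numbers $x_k,y_k=O(n)$ for which $r^k_w=x_kw+y_kw''$ has $\mu(r^k)=(0,a_k^*,0,c_k^*)$. Then $r^0=0$, and for $k<n$,
$$\mu(f^k+r^k)=\operatorname{diag}(1,\tfrac14,\tfrac12,1)\,\mu(r^{k+1}).$$

This is condition (4) for the following force. In direction $j$, it is $f^k_w+r^k_w$ on $w(s)$ and $-r_w^{k+1}(2s)$ on $\frac14w(2s)$. In the other directions it is zero.

Take the source given by Lemma 4, compose it with $x\mapsto2^kx$, and assign it to levels $k$ and $k+1$. It has norm $O(n)$, and the defect vanishes on its support. Sum over $k<n$. By (3), this gives the required force at every level below $n$, and the force $-r^n_w(2^ns)$ at level $n$.

Finally, for each $w$, take the tuple with label $(n,w)$ in position $j$ and one fixed zero profile in all other positions. Add to its source the function $(f_w^n+r_w^n)(2^ne_j\cdot x)$. The defect of this tuple is $O(4^{-n})$ everywhere. By (3), these terms correct the force at level $n$. In each other direction their total force is the constant $\sum_w\int(f^n_w+r^n_w)=0$. ∎

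## 5. One profile per direction

We now lay the labels side by side in a single profile, and make its support avoid prescribed sets. Put $\eta_0=1/(8J^2)$.

**Lemma 6.** Let $p>\lambda^2$ be prime. Let $A_1,\dots,A_J\subset\mathbb Z/p$ have equal size, at least $(1-\eta_0)p$. Then there is a real function on $(\mathbb Z/p)^2$, supported in
$$Z=\{k:\ e_j\cdot k\in A_j\text{ for all }j\},$$
whose mean is $1$ on every line $\{e_j\cdot k=t\}$ with $t\in A_j$.

*Proof.* By duality, it suffices to show the following. If functions $\psi_j:A_j\to\mathbb R$ satisfy $\sum_j\psi_j(e_j\cdot k)=0$ on $Z$, then their means $m_j$ sum to zero.

Let $\Lambda=\max_j\|\psi_j-m_j\|_\infty$. A line $\{e_j\cdot k=t\}$ with $t\in A_j$ has at least $(1-J\eta_0)p$ points in $Z$. For $i\neq j$, the map $k\mapsto e_i\cdot k$ is injective on this line, since $0<|\det(e_i,e_j)|<p$. So the image of those points omits at most $J\eta_0p$ elements of $A_i$. Averaging over them gives
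$$\Big|\psi_j(t)+\sum_{i\ne j}m_i\Big|\le2J^2\eta_0\Lambda=\Lambda/4.$$
Averaging in $t$ gives $|\sum_im_i|\le\Lambda/4$. Together these give $\Lambda\le\Lambda/2$. Hence $\Lambda=0$ and $\sum_im_i=0$. ∎

Write $X\lessapprox Y$ if $X\le n^CY$ with $C$ independent of $n\ge2$.

**Proposition 7.** Fix $\eta>0$ and closed sets $O_j\subset\mathbb T$ with $|O_j|<\eta_0$. For every $n\ge2$ there are profiles $\varphi_j$, a function $g\in L^2(\mathbb T^2)$, a number $E>0$ and sets $X_j\subset\mathbb T$ such that:

1. $-\varphi_j''-E\varphi_j=R_jg$ for every $j$.
2. $E+\|g\|+\|\varphi_j\|_{W^{2,\infty}}+\|\varphi_j\|^{-1}\lessapprox1$.
3. $D_\varphi\lessapprox4^{-n}$ on $\operatorname{supp}g$.
4. $X_j$ contains $\operatorname{supp}\varphi_j$ and $e_j\cdot\operatorname{supp}g$. It is a union of $\lessapprox1$ closed intervals, and $|X_j|\le\eta$.
5. $\operatorname{dist}(X_j,O_j)\ge c>0$, with $c$ independent of $n$.

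*Proof.* **Step 1: properties 1–4.** Number the labels of (8) as $\ell=0,\dots,L-1$, where $L=O(n)$. Choose $\sigma_\ell\in(0,1)$ near which $v_\ell$ vanishes, and put $I_\ell=[2\ell+\sigma_\ell,\,2\ell+\sigma_\ell+1)$.

By Bertrand's postulate, choose distinct primes $p_1,\dots,p_J=O(n)$ larger than $\max(\lambda^2,2L,2L/\eta)$. Put $M=\prod_jp_j$. Define $V_j=v_\ell$ on $I_\ell+p_j\mathbb Z$, and $V_j=0$ elsewhere. This function is $C^{1,1}$ and vanishes near $0$.

Say that $X\in\mathbb R^2/M\mathbb Z^2$ has *type* $\boldsymbol\ell$ if $e_i\cdot X\in I_{\ell_i}+p_i\mathbb Z$ for all $i$. Given a source $(g_{\boldsymbol\ell})$ with force $f$, put $G(X)=g_{\boldsymbol\ell}(X)$ at points of type $\boldsymbol\ell$, and $G=0$ at points with no type.

Write $X=x+k$ with $x\in[0,1)^2$ and $k\in(\mathbb Z/M)^2$. For fixed $x$, having type $\boldsymbol\ell$ means
$$e_i\cdot k\equiv o_i\pmod{p_i}\quad\text{for all }i,$$
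where $o_i$ is the integer with $e_i\cdot x+o_i\in I_{\ell_i}$. Among these $k$, the number $e_j\cdot k$ takes each value $t\in\mathbb Z/M$ with $t\equiv o_j\pmod{p_j}$ exactly $p_j$ times. Indeed, there is one solution modulo each $p_i$ with $i\ne j$, and there are $p_j$ solutions modulo $p_j$.

Therefore, for every test function $\psi$ on $\mathbb R/M\mathbb Z$,
$$\int G(X)\psi(e_j\cdot X)\,dX=p_j\sum_\ell\int_{(I_\ell+p_j\mathbb Z)/M\mathbb Z}f_{j,\ell}\,\psi .$$
So $R_j[G(M\,\cdot)](s)$ equals $(p_j/M)f_{j,\ell}(Ms)$ when $Ms\in I_\ell+p_j\mathbb Z$, and is zero for all other $s$.

Apply this to the source $\sum_j(M^3/p_j)g^j$ from Lemma 5, and set
$$\varphi_j(s)=V_j(Ms),\qquad g(x)=G(Mx),\qquad E=M^2E_n,\qquad X_j=\{s:Ms\in[0,2L]+p_j\mathbb Z\}.$$
Property 1 follows from the formula just proved. We have $M\lessapprox1$, $\|\varphi_j\|^2\ge c/p_j$ and $|X_j|=2L/p_j$. Also $D_\varphi(x)\le M^2D_{\boldsymbol\ell}(Mx)$ when $Mx$ has type $\boldsymbol\ell$. These facts give properties 2–4.

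**Step 2: avoiding $O_j$.** Fix a prime $p>\lambda^2$, independent of $n$, so large that each $O_j$ meets at most $\eta_0p$ of the intervals $[t/p,(t+1)/p]$. Choose sets $A_j\subset\mathbb Z/p$ of size $p-\lfloor\eta_0p\rfloor$ that index intervals disjoint from $O_j$. Call these intervals *allowed* for $j$.

Put $\varphi^*_j(s)=\varphi_j(ps)$ on allowed intervals, and $\varphi_j^*=0$ elsewhere. This is a profile because $\varphi_j$ vanishes near $0$.

For $x\in[0,1)^2$, let $\omega_x$ be the function given by Lemma 6 for the sets $A_j-\lfloor e_j\cdot x\rfloor$. Only finitely many such functions are needed. Put
$$g^*\big((x+k)/p\big)=p^2g(x)\,\omega_x(k),\qquad k\in(\mathbb Z/p)^2.$$
Summing over the lines $e_j\cdot k+\lfloor e_j\cdot x\rfloor=t$ gives
$$\int g^*(x)\psi(e_j\cdot x)\,dx=p\sum_{t\in A_j}\int_0^1(R_jg)(\sigma)\,\psi\Big(\frac{\sigma+t}p\Big)\,d\sigma .$$
So $R_jg^*(s)=p^2(R_jg)(ps)$ on allowed intervals, and $R_jg^*=0$ elsewhere. Hence property 1 holds for $\varphi^*$, $g^*$ and $p^2E$.

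Where $g^*(x)\ne0$, every $e_j\cdot x$ lies in an allowed interval, so $D_{\varphi^*}(x)\le p^2D_\varphi(px)$. Let $X_j^*$ be the set of allowed $s$ with $ps\in X_j$. All five properties hold for the starred objects. ∎

## 6. Proof of Theorem 1

**Proposition 8.** Fix $N\ge4$, $\eta>0$ and closed sets $O_j$ with $|O_j|<\eta_0$. There are arbitrarily large $q$ for which the following holds, with $A=q^{3/N}$. There exist $u=u_0+u_1\in H^2(\mathbb T^2)$, $F\in L^2$, a nonempty compact set $K_0\supset\operatorname{supp}F$, and closed sets $Y_j\subset\mathbb T\setminus O_j$ with $|Y_j|\le\eta$, such that:

1. $\|u\|=1$, $\ \|u_1\|\le A/q$, $\ \|F\|\le A$ and $\|(-\Delta-q^2)u-F\|\le1/q$.
2. $|u_0|\le A/q$ on $K=\{x:\operatorname{dist}(x,K_0)\le(qA)^{-1}\}$.
3. $e_j\cdot K\subset Y_j$ for every $j$, and $u_0$ vanishes outside $T=\bigcup_j\{x:e_j\cdot x\in Y_j\}$.

*Proof.* Apply Proposition 7 with $\eta/2$ and large $n$. Put
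$$m=4^n,\qquad\delta=m^{-1/2+1/N},\qquad\rho=m^{-1/N},\qquad q^2=4\pi^2m^2\lambda^2+\lambda^2E.$$
Fix a smooth radial function $\chi\ge0$ of integral $1$, supported in the unit disc. Convolve $g$ and $\varphi_j(e_j\cdot x)$ with $\delta^{-2}\chi(\cdot/\delta)$, and call the results $\tilde g$ and $\tilde\varphi_j(e_j\cdot x)$. Then $-\tilde\varphi_j''-E\tilde\varphi_j=R_j\tilde g$.

Let $G$ be the $\mathbb Z^2$-periodization of $\rho^{-2}\chi(\cdot/\rho)/\hat\chi(\rho e_1)$. Then $|G|\le C\rho^{-2}$, and $\hat G(\kappa)=1$ whenever $|\kappa|=\lambda$. Define
$$F(x)=\lambda^2\tilde g(x)G(mx),\qquad u_0(x)=2\sum_j\tilde\varphi_j(e_j\cdot x)\cos(2\pi m\,e_j^\perp\cdot x).$$
Then
$$(-\Delta-q^2)u_0=2\lambda^2\sum_j(R_j\tilde g)(e_j\cdot x)\cos(2\pi m\,e_j^\perp\cdot x).\tag{9}$$

*The corrector.* Since $\delta m^{1/2}=m^{1/N}$, the frequencies $|\xi|>m^{1/2}/2$ contribute $O(m^{-\infty})$ in $L^2$ to $\tilde g$ and to $\tilde\varphi_j(e_j\cdot x)$. Up to this error, $F$ is a sum over the distinct frequencies $m\kappa+\xi$ with $\kappa\in\mathbb Z^2$ and $|\xi|\le m^{1/2}/2$.

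The terms with $|\kappa|=\lambda$ and $\kappa\cdot\xi=0$ sum to (9), up to $O(m^{-\infty})$. Let $F_1$ be the sum of the other terms. Then $\|F_1\|+\|F\|\lessapprox\rho^{-2}$.

At the frequency $m\kappa+\xi$, the symbol of $-\Delta-q^2$ is
$$4\pi^2\big(m^2(|\kappa|^2-\lambda^2)+2m\,\kappa\cdot\xi+|\xi|^2\big)-\lambda^2E.$$
If $|\kappa|=\lambda$ and $\kappa\cdot\xi\ne0$, its modulus is at least $m$. If $|\kappa|\ne\lambda$, then $\big||m\kappa+\xi|-m\lambda\big|\ge cm$, so its modulus is at least $c'm^2$.

Dividing $F_1$ by the symbol gives $u_1\in H^2$ with
$$\|u_1\|\lessapprox m^{-1+2/N},\qquad(-\Delta-q^2)(u_0+u_1)=F+O_{L^2}(m^{-\infty}).$$
The $2J$ beams in $u_0$ are orthogonal up to $O(m^{-\infty})$, and $\|\tilde\varphi_j-\varphi_j\|\lessapprox\delta$. Hence $\|u_0+u_1\|^{-1}\lessapprox1$.

*Cancellation.* Put
$$K_0=\{x:\operatorname{dist}(x,\operatorname{supp}g)\le\delta,\ \operatorname{dist}(mx,\mathbb Z^2)\le\rho\}.$$
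This set contains $\operatorname{supp}F$. The function $g$ is nonzero, because $\varphi_j\neq0$ vanishes on an interval and so cannot solve the homogeneous equation. Since $m\delta\to\infty$, the set $K_0$ is nonempty.

Let $x\in K$. Then $\operatorname{dist}(x,\operatorname{supp}g)\le2\delta$, and $mx\in z+\mathbb Z^2$ with $|z|\le2\rho$. By properties 2 and 3 of Proposition 7 and Taylor's formula, $|h_\gamma|\lessapprox\delta^2$ within distance $3\delta$ of $\operatorname{supp}g$. After convolution,
$$\Big|\sum_je_j^\gamma\,\tilde\varphi_j(e_j\cdot x)\Big|\lessapprox\delta^2\qquad(|\gamma|\le N).$$
Now $\cos(2\pi e_j^\perp\cdot z)$ is a polynomial of degree at most $N$ in $e_j$, with bounded coefficients independent of $j$, plus $O(\rho^{N+1})$. Therefore
$$|u_0(x)|\lessapprox\delta^2+\rho^{N+1}\le2m^{-1+2/N}.$$

Divide $u_0$, $u_1$ and $F$ by $\|u_0+u_1\|$. Since $q\asymp m$ and $n^C=o(m^{1/N})$, statements 1 and 2 hold for large $n$.

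Let $Y_j$ be the closed $2\lambda\delta$-neighbourhood of $X_j$. Properties 4 and 5 of Proposition 7 give the remaining claims. ∎

**Lemma 9.** Take $u,F,q,A$ from Proposition 8. Let $b\le1$ be a damping and let $0<a\le1$. If
$$\|b^{1/2}u\|\le3A/q\qquad\text{and}\qquad\|F\|_{L^2(\{b<a\})}\le1/q,$$
then $\|P_b(q)^{-1}\|\ge aq/(25A^2)$.

*Proof.* Write $P=P_b(q)$ and $\Gamma=\|P^{-1}\|$. If $P^*v=h$, taking imaginary parts gives
$$q\|b^{1/2}v\|^2\le\|h\|\|v\|\le\Gamma\|h\|^2.$$
By duality, $\|P^{-1}b^{1/2}\|\le(\Gamma/q)^{1/2}$.

We have $Pu=b^{1/2}H+f$, where $\|f\|\le2/q$ and
$$H=\mathbf 1_{\{b\ge a\}}b^{-1/2}F+iqb^{1/2}u,\qquad\|H\|\le4Aa^{-1/2}.$$
Hence $1\le4A(\Gamma/(aq))^{1/2}+2\Gamma/q$. If $\Gamma<aq/(25A^2)$, the right side is less than $4/5+2/25<1$. ∎

**Completion of the proof.** Apply Proposition 8 successively, at stages $\nu=1,2,\dots$, with $q_\nu\to\infty$. At each stage, $|T^\nu|$ can be made as small as we like. By absolute continuity of the integral, we may therefore arrange that $T^{>\nu}=\bigcup_{i>\nu}T^i$ satisfies
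$$\|u_0^\nu\|_{L^2(T^{>\nu})}+\|F^\nu\|_{L^2(T^{>\nu})}\le1/q_\nu,\qquad|T^{>1}|<|K^1|.\tag{10}$$

*Parts (a) and (b).* Keep $N$ fixed and large. At stage $\nu$, take $\eta\le2^{-\nu}\eta_0$ and $O_j=\bigcup_{i<\nu}Y_j^i$. By statement 3, $u_0^\nu$ vanishes on $K^i$ for $i<\nu$. Statements 1 and 2 and (10) then give
$$\|b^{1/2}u^\nu\|\le3A_\nu/q_\nu$$
for every $0\le b\le1$ that vanishes outside $\bigcup_iK^i$.

For (a), put $r_\nu=(q_\nu A_\nu)^{-1}$ and
$$b(x)=\sup_\nu\big(r_\nu-\operatorname{dist}(x,K_0^\nu)\big)_+^\theta.$$
This function is $\theta$-Hölder, and $b\ge r_\nu^\theta$ on $K_0^\nu$. Lemma 9 gives
$$\|P_b(q_\nu)^{-1}\|\ge\tfrac1{25}\,q_\nu^{\,1-\theta-9/N}.$$
By (2), $\alpha(b)\le(2-\theta-9/N)^{-1}$.

For (b), take $\Omega=\bigcup_\nu\operatorname{int}K^\nu$ and $a=1$. This gives $\alpha(\mathbf 1_\Omega)\le(2-6/N)^{-1}$. Since $N$ can be arbitrarily large, (a) and (b) follow.

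*Part (c).* At stage $\nu$, take $N=\nu+3$ and $O_j=\emptyset$. Put
$$\Omega=\bigcup_\nu\,(K^\nu\setminus T^{>\nu}).$$
By (10), $|\Omega|>0$. The function $u_0^\nu$ vanishes on $K^i\setminus T^{>i}$ for $i<\nu$. Also $\operatorname{supp}F^\nu\setminus\Omega\subset T^{>\nu}$. So Lemma 9 applies with $b=\mathbf 1_\Omega$ and $a=1$, and gives
$$\|P_b(q_\nu)^{-1}\|\ge\tfrac1{25}\,q_\nu^{\,1-6/(\nu+3)}.$$
By (2), $\alpha(b)\le1/2$. The reverse inequality is the result of [AL, BZ] recalled in the introduction. ∎

## 7. Proof of Theorem 2

Notation in this section is independent of Sections 2–6. We use the Turán–Nazarov inequality [Na]. If $p(r)=\sum_{a=1}^Jc_ae^{i\lambda_ar}$ with real $\lambda_a$, and $Z\subset[0,1]$ has positive measure, then
$$\sup_{[0,1]}|p|\le(C/|Z|)^{J-1}\sup_Z|p|.\tag{11}$$

Write Fourier series in terms of $e^{ik\cdot x}$, $k\in2\pi\mathbb Z^2$. Fix a nonzero $0\le\chi\in C_c^\infty(\omega)$. Choose $R\ge2\pi$ with $\sum_{|k|>R}|\hat\chi(k)|\le\hat\chi(0)/2$. Let $\mathcal D$ be the set of primitive $e\in\mathbb Z^2$ with $2\pi|e|\le R$. Put
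$$J=|\mathcal D|,\qquad\sigma=\frac1{400J},\qquad A=q^\sigma,\qquad W=q^{1/10}.$$
Note that $A^4W^{-1/(8J)}\to0$.

We claim that $\|P_b(q)^{-1}\|\le q^{1-2\sigma}$ for large $q$. By (2), this proves the theorem.

Suppose not. Then for arbitrarily large $q$ there is $u$ with $\|u\|=1$ and $\|P_b(q)u\|\le A^2/q$. Put $F=(-\Delta-q^2)u$. Taking the imaginary part of $\langle P_b(q)u,u\rangle$ gives the first of the following bounds, and the others follow from it:
$$\|b^{1/2}u\|\le A/q,\qquad\|F\|\le CA,\qquad\int|F||u|\le2A^2/q.\tag{12}$$

**Step 1: reduction to finitely many beams.** Let $\Sigma=\{k:\big||k|^2-q^2\big|\le W\}$. The part of $u$ with frequencies outside $\Sigma$ has norm at most $CA/W$.

For $e\in\mathcal D$, let $L_e$ be the lattice line $k\cdot e^\perp=n_e$, where $n_e\in2\pi\mathbb Z$ is nearest to $|e|q$. If $k\in\Sigma$ and $|k\cdot e|\le q^{1/4}$, then $(k\cdot e^\perp)^2=|e|^2q^2+O(q^{1/2})$. So $k\in L_e\cup L_{-e}$. On $L_e\cap\Sigma$, the number $(k\cdot e)^2$ lies in an interval of length $O(W)$, so this set has $O(W^{1/2})$ points.

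By pigeonhole, there is $Y\in[W,q^{1/4}-W]$ such that no $k\in\Sigma$ satisfies
$$Y<\min_{e\in\mathcal D}|k\cdot e|\le Y+W.$$
Put $\Sigma_e=\{k\in\Sigma\cap L_e:|k\cdot e|\le Y\}$, and let $\Sigma'$ be the rest of $\Sigma$. On $\Sigma_e$,
$$k/q=e^\perp/|e|+O(q^{-3/4}).\tag{13}$$
Thus $\Sigma'$ and the sets $\Sigma_e$ are at mutual distances at least $W/R$. Let $u'$ and $u_e$ be the corresponding Fourier projections of $u$. The rapid decay of $\hat\chi$ and (12) give
$$\int\chi|u'|^2+\sum_e\int\chi|u_e|^2\le C(A/W)^2.$$

If $k$ and $k+\xi$ lie in $\Sigma$ with $0<|\xi|\le R$, then $|k\cdot\xi|\le W+R^2/2$, which forces $k\notin\Sigma'$. So distinct points of $\Sigma'$ are more than $R$ apart. The choice of $R$ then gives $\int\chi|u'|^2\ge\frac12\hat\chi(0)\|u'\|^2$. This is the usual separated-frequency argument, as in [Ja]. Hence
$$\Big\|u-\sum_eu_e\Big\|\le CA/W.$$

Choose $e$ with $\|u_e\|\ge1/(2J)$. Let $U$ be the projection of $u$ on the whole line $L_e$. By (13), this line misses $\Sigma_{e'}$ for $e'\ne e$. So $\|U-u_e\|\le CA/W$.

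**Step 2: the source is small where the beam is not.** Put $\tau=W^{-1/2}$, $t=W^{-1/4}$ and $S=\{|U|>t,\ |u|<\tau\}$. Fix a unit vector $v$ for which the numbers $\lambda_{e'}=v\cdot e'^\perp/|e'|$, $e'\in\mathcal D$, are distinct. Put
$$p_x(r)=\sum_{e'\in\mathcal D}u_{e'}(x)e^{i\lambda_{e'}r}.$$
By Step 1, uniformly for $0\le r\le1$,
$$\|u(x+rv/q)-p_x(r)\|_{L^2_x}+\|U(x+rv/q)-e^{i\lambda_er}u_e(x)\|_{L^2_x}\le CA/W.\tag{14}$$

Linear independence of the exponentials gives $\sup_{[0,1]}|p_x|\ge c|u_e(x)|$. So if $|u_e(x)|>t/2$, then (11) gives
$$\big|\{r\in[0,1]:|p_x(r)|<2\tau\}\big|\le C(\tau/t)^{1/J}.$$
Write $|S|=\int\!\int_0^1\mathbf 1_S(x+rv/q)\,dr\,dx$, and apply Chebyshev's inequality to (14). We obtain
$$|S|\le C\Big(\frac A{W\tau}\Big)^2+C(\tau/t)^{1/J}\le CW^{-1/(4J)}.$$
With (12), this yields
$$\int_{|U|>t}|F|\le\|F\|\,|S|^{1/2}+\frac{2A^2}{q\tau}\le CAW^{-1/(8J)}.\tag{15}$$

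**Step 3: a one-dimensional argument.** This step is a quantitative counterpart of the one-dimensional argument in [De].

Use orthonormal coordinates $(s,y)$ along $e$ and $e^\perp$. Write $U=\varphi(s)e^{i\eta y}$, where $\eta=n_e/|e|$. Write the projection of $F$ on $L_e$ as $G(s)e^{i\eta y}$. Then
$$-\varphi''-E\varphi=G,\qquad E=q^2-\eta^2.$$
Both functions are $|e|^{-1}$-periodic up to the same unimodular factor. Norms and integrals below are over one period.

We have $c\le\|\varphi\|\le C$ and $\|G\|\le CA$. Step 1 gives $\|\varphi\|_{L^2(I)}\le CA/W$ on an interval $I$ depending only on $\chi$ and $e$. Since $G(s)$ is the average of $Fe^{-i\eta y}$ over a closed geodesic, (15) gives
$$\int_{|\varphi|>t}|G|\le CAW^{-1/(8J)}.$$

If $E<0$, then $|E|\|\varphi\|\le\|G\|$. If $E\ge1$, variation of constants gives $\|\varphi\|\le C(\|\varphi\|_{L^2(I)}+E^{-1/2}\|G\|)$. Thus $|E|\le CA^2$, and therefore $\|\varphi\|_{H^2}\le CA^2$.

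For real $f$, let $f_t$ be its truncation to $[-t,t]$. Integration by parts gives
$$\int_{|f|\le t}|f'|^2=\int f_t'f'\le t\big(2\|f'\|_\infty+\|f''\|_{L^1}\big).$$
Apply this to the real and imaginary parts of $\varphi$. We get $\int_{|\varphi|\le t}|\varphi'|^2\le CtA^2$.

Let $H=|\varphi'|^2+E|\varphi|^2$, so that $H'=-2\operatorname{Re}(G\bar\varphi')$. Splitting at $|\varphi|=t$ gives
$$\int|H'|\le CA^3W^{-1/(8J)}+CA^2t^{1/2}=o(1).$$
Interpolation gives $\|\varphi'\|^2_{L^2(I)}\le C\|\varphi\|_{L^2(I)}\|\varphi\|_{H^2}\le CA^3/W$. Hence $\int_I|H|=o(1)$, and so $H=o(1)$ uniformly.

The same splitting gives
$$\int\big(|\varphi'|^2-E|\varphi|^2\big)=\int G\bar\varphi=o(1).$$
Adding $\int H=o(1)$ shows that $\|\varphi'\|\to0$. Since $\|\varphi\|_{L^2(I)}\to0$, it follows that $\|\varphi\|\to0$. This contradicts $\|\varphi\|\ge c$. ∎
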